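\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\A}{\mathbb A}\newcommand{\CC}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\U}{\mathrm U}
\newcommand{\Nrd}{\mathrm{Nrd}}\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\sgn}{\mathrm{sgn}}\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\rk}{\operatorname{rank}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\frko}{\mathfrak o}\newcommand{\frkO}{\mathfrak O}
\newcommand{\frkP}{\mathfrak P}\newcommand{\frkq}{\mathfrak q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
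\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Vanishing of odd degree cohomology]{Vanishing of odd degree cohomology for arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge5$ be odd, and let $\Gamma$ be a cocompact congruence lattice in $\SO^0(n,1)$ attached to a skew-Hermitian form over a quaternion division algebra $D$. Suppose that the level of $\Gamma$ satisfies an explicit condition at one finite place where $D$ ramifies. Then we prove that $H^j(\Gamma,E)=0$ for every odd $j<n/3$ and every finite dimensional representation $E$ of $\SO^0(n,1)$, whatever the level at the other places. As an application, we obtain closed hyperbolic $n$-manifolds of arbitrarily large injectivity radius whose Betti number $b_j$, for $0<j<n/3$, is zero exactly when $j$ is odd. We also obtain towers of compact orthogonal Shimura varieties of Picard number one.
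\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a closed orientable hyperbolic manifold of dimension $n$, and let $b_j(M)$ be its $j$-th Betti number. When $M$ is arithmetic, there are several ways to produce cohomology in its congruence covers. Totally geodesic cycles were used by Millson \cite{Mi} and Millson--Raghunathan \cite{MR}, and automorphic forms by Li \cite{Li} and Bergeron--Clozel \cite{BC13}. In this paper we consider the opposite question.

\begin{problem}\label{prob}
Let $0<j<n/2$. Does there exist a closed orientable hyperbolic $n$-manifold $M$ with $b_j(M)=0$? Can its injectivity radius be arbitrarily large?
\end{problem}

For $n=3$, Calegari and Dunfield \cite{CD} constructed rational homology spheres of arbitrarily large injectivity radius under certain hypotheses, which Boston and Ellenberg \cite{BE} removed. Bergeron and Clozel \cite{BC17} proved that $b_1=0$ for the congruence $7$-manifolds coming from triality, and Chen \cite{Ch} found a closed hyperbolic $5$-manifold with $b_1=0$. We know of no earlier example in which $b_j=0$ for some $j$ with $3\le j\le n-3$. We solve the problem for all odd $j<n/3$ at once, in every odd dimension.

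\begin{theorem}\label{th.intro} {\rm (cf. Theorems \ref{th.hyperbolic} and \ref{th.examples}.)}
Let $n\ge5$ be odd. Then there exists a tower $M_1\leftarrow M_2\leftarrow\cdots$ of finite covers of closed orientable hyperbolic $n$-manifolds, with injectivity radius tending to infinity, such that for all $k$ and all $0<j<n/3$
\[b_j(M_k)=0\quad\text{if and only if $j$ is odd.}\]
For such odd $j$ we also have $H^j(M_k,E)=0$ for every finite dimensional representation $E$ of $\SO^0(n,1)$.
\end{theorem}

We do not treat even $n$, nor the degrees $n/3\le j<n/2$. Our results use the weak transfer from classical groups to general linear groups, due to Arthur and Shin \cite{Sh}. Like \cite{BC13}, it rests on the weighted fundamental lemma, whose remaining cases are proved in the recent preprint \cite{HD}.

The manifolds $M_k$ come from the unitary group $G$ of a skew-Hermitian form over a quaternion algebra $D$, and their level is kept fixed at a finite place $v$ where $D$ ramifies. Clozel \cite{Cl} used a condition at one finite place to prove vanishing theorems for certain unitary Shimura varieties. For hyperbolic manifolds attached to quadratic forms, Bergeron, Millson and Moeglin \cite{BMM} showed that a class of degree $j<n/3$ gives a pole of a standard $L$-function and is therefore a theta lift. We also pass from cohomology to a pole, but we then show that the pole cannot exist.

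The proof has a global part and a local part. Let $\pi$ be an automorphic representation of $G$ contributing to $H^j$. Its archimedean doubling integral has a pole, which forces a trivial zero of many twists of $L(s,\pi)$. Comparing this with the weak transfer, we find a twist which has a pole. (Trivial zeros of twists were used to study non-tempered archimedean components by Luo, Rudnick and Sarnak \cite{LRS}.) We thus get a pole of a Siegel Eisenstein series on the doubled group, and a Laurent coefficient of rank exactly $j$ in the sense of Howe \cite{Ho}. The local part is the following statement.

\begin{theorem}\label{th.intro-local} {\rm (cf. Theorem \ref{th.local}.)}
Let $j<n/3$ be odd. A smooth representation of rank $j$ of the doubled group at $v$ is never generated by a vector fixed under the unitary group of a unimodular lattice made of $(j+1)/2$ hyperbolic planes.
\end{theorem}

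Our treatment of the Eisenstein series follows Kudla--Rallis \cite{KR} in using singular Fourier expansions. It follows Ikeda \cite{Ik}, Weissman \cite{We} and Hanzer--Savin \cite{HS} in using the Fourier--Jacobi functor. For the general relation between poles and theta lifts for quaternionic groups, see Yamana \cite{Ya}.

Sections 2 and 3 collect what we need on the groups and on their $L$-functions. Section 4 draws a consequence from the weak transfer. The main results are stated in Section 5. Section 6 contains the local theory at $v$, and Section 7 three auxiliary results. The main results are proved in Sections 8 and 9, and explicit examples are given in Section 10.

\smallskip
{\sc Notation.} For a number field $F$ we write $\A$ for its adele ring and $\A_f$ for the finite adeles, and we fix a non-trivial character $\psi$ of $F\backslash\A$. Hecke characters are unitary. The main involution, reduced trace and reduced norm of a quaternion algebra are written $x\mapsto\bar x$, $\Trd$ and $\Nrd$. Dimensions of vector spaces over a quaternion division algebra, and ranks of forms on them, are taken over that algebra. A Lagrangian is a maximal totally isotropic subspace of a hyperbolic space. The identity component of $\SO(p,q)$ is $\SO^0(p,q)$.

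\section{Quaternionic unitary groups}
Let $F\neq\QQ$ be a totally real field and $v_0$ a real place of $F$. Let $D$ be a quaternion division algebra over $F$ which splits at all real places. We fix a finite place $v$ at which $D$ ramifies. Let $\frko$ be the ring of integers of $F_v$, $\frkO$ the maximal order of $D_v$, and $\frkP$ its maximal ideal.

Let $V$ be a right $D$-vector space of dimension $m\ge3$ with a non-degenerate skew-Hermitian form $h$, so that $h(xa,yb)=\bar a h(x,y)b$ and $h(y,x)=-\overline{h(x,y)}$. Let $G$ be the identity component of $\U(V)$. It is an inner form of a quasi-split $\SO(2m)$. An isometry of a skew-Hermitian space over a quaternion division algebra has reduced norm one, so $G$ and $\U(V)$ have the same points over $F$ and over $F_v$. At a real place, Morita equivalence turns $V$ into a real quadratic space of dimension $2m$. We assume that this space is definite at all real places other than $v_0$, and that at $v_0$ it is a space $V_\RR$ of signature $(p,q)$ with $p,q\ge1$. In particular $V$ is anisotropic, and $G(F)\backslash G(\A)$ is compact.

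\begin{definition}\label{def.large}
Let $e_1,f_1,\dots,e_a,f_a$ be vectors in a skew-Hermitian space over $D_v$ with $h(e_i,e_k)=h(f_i,f_k)=0$ and $h(e_i,f_k)=\delta_{ik}$. We call $L=\bigoplus_i(e_i\frkO\oplus f_i\frkO)$ a \emph{hyperbolic lattice of index $a$}. We let its isometry group $\U(L)$ act trivially on $L^\perp$. An open compact subgroup of $G(F_v)$ is \emph{$a$-large} if it contains $\U(L)$ for some hyperbolic lattice $L\subset V_v$ of index $a$.
\end{definition}

Such subgroups exist when the Witt index of $V_v$ is at least $a$. For an open compact subgroup $K=K_v\times K^v$ of $G(\A_f)$, put
\[\Gamma_K=\{\gamma\in G(F)\cap K\mid \gamma_{v_0}\in\SO^0(p,q)\}.\]
This is a cocompact lattice in $\SO^0(p,q)$, and it is torsion-free if $K^v$ is small enough. Let $M_K$ be the corresponding locally symmetric space.

Let $1\le j<p/2$ and let $\lambda\in\ZZ^m$ satisfy $\lambda_1\ge\dots\ge\lambda_j\ge\lambda_{j+1}=\dots=\lambda_m=0$. We write $A_j(\lambda)$ for the irreducible unitary Vogan--Zuckerman representation of $\SO^0(p,q)$ with Levi subgroup $\U(1)^j\times\SO^0(p-2j,q)$ and weight $\lambda$. Fix isotropic vectors $e_\pm\in V_\RR$ with $(e_+,e_-)=1$. For $x\in\RR^\times$, let $a(x)$ act by $x^{-1}$ on $e_+$, by $x$ on $e_-$, and trivially on their orthogonal complement.

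\begin{proposition}\label{prop.VZ}
Put $J=A_j(\lambda)$, and suppose that $j\le m-2$.
\begin{itemize}
\item[(1)] The infinitesimal character of $J$ is that of the finite dimensional representation of highest weight $\lambda$.
\item[(2)] $J$ contains the representation of $\SO(p)$ of highest weight $(\lambda_1+q,\dots,\lambda_j+q,0,\dots,0)$.
\item[(3)] There are $\epsilon>0$ and finitely many $\mu\in\CC$ with $\mathrm{Re}\,\mu=-j$ such that, for smooth vectors $u,u'$,
\[\langle J(a(e^{-t}))u,u'\rangle=\sum_\mu p_\mu(t;u,u')e^{\mu t}+O(e^{-(j+\epsilon)t})\qquad(t\to+\infty).\]
Here $p_\mu$ is a polynomial in $t$ of bounded degree which is continuous in $(u,u')$, and $p_{-j}$ is not identically zero.
\end{itemize}
\end{proposition}
\begin{proof}
For (1) and (2), see \cite[Theorem 5.3]{VZ}. By \cite[Theorem 6.16]{VZ}, the continuous part of the Langlands parameter of $J$ is the half-sum $\nu=(m-1-j,m-2-j,\dots)$ of the positive restricted roots of $\SO(p-2j,q)$. The half-sum for $\SO(p,q)$ is $\rho=(m-1,m-2,\dots)$. The exponent $\nu-\rho$ occurs in the Langlands quotient, and dominates the real parts of its other exponents (\cite[Lemma 7.23 and Proposition 8.61]{Kn}). Its first coordinate is $-j$. Hence (3) follows from the asymptotic expansion of matrix coefficients of smooth vectors (\cite[Section 15.2]{Wa92}).
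\end{proof}

The classification in \cite{VZ} and Matsushima's formula \cite[Chapter VII]{BW} give the following (see also \cite{BMM}).

\begin{proposition}\label{prop.Matsushima}
Suppose that $\Gamma_K$ is torsion-free, and that one of the following holds:
\begin{itemize}
\item[(1)] $q=1$, $1\le j\le m-2$, and $H^j(M_K,E)\ne0$ for some finite dimensional representation $E$ of $\SO^0(p,1)$;
\item[(2)] $q=2$, $1\le j<p/2$, and the primitive part of $H^{j,j}(M_K)$ is non-zero.
\end{itemize}
Then there is an irreducible automorphic representation $\pi$ of $G(\A)$ such that $\pi^K\ne0$ and the restriction of $\pi_{v_0}$ to $\SO^0(p,q)$ contains some $A_j(\lambda)$.
\end{proposition}

\section{Eisenstein series and standard $L$-functions}
Put $W=V\oplus V$ with the form $h\oplus(-h)$, which we again call $h$. Let $H$ be the identity component of $\U(W)$, and $\iota:G\times G\to H$ the natural embedding. Let $P$ be the stabilizer of the Lagrangian $\Delta=\{(x,x)\}$.

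For a totally isotropic subspace $X$ of $W$, let $N_X$ be the commutative unipotent group generated by the transvections
\[t_{x,c}:y\mapsto y+x\,c\,h(x,y)\qquad(x\in X,\ c\in F).\]
Its characters $\psi_\beta$ are indexed by the Hermitian forms $\beta$ on $X$, through $\psi_\beta(t_{x,c})=\psi(c\beta(x,x))$. We use the same notation over $F_v$. The group $N_\Delta$ is the unipotent radical of $P$. A smooth function $\xi$ on $H(F)\backslash H(\A)$ is the sum of its Fourier coefficients $\xi_\beta$ along $N_\Delta$. We call $\xi$ \emph{singular} if $\xi_\beta=0$ for every non-degenerate $\beta$.

For a Hecke character $\chi$, let $I(s,\chi)$ be the space of smooth functions $f$ on $H(\A)$ such that
\[f(bg)=\chi(\Nrd(b|_\Delta))\,|\Nrd(b|_\Delta)|^{s+m-1/2}f(g)\qquad(b\in P(\A)).\]
We define the local spaces $I_w(s,\chi_w)$ in the same way. Sections are not required to be finite under a maximal compact subgroup at infinity. For a holomorphic section $f_s$, the Eisenstein series
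\[E(g,f_s)=\sum_{\gamma\in P(F)\backslash H(F)}f_s(\gamma g)\]
continues meromorphically to $\CC$ (see \cite{La} for smooth sections). For a finite set $S$ of places containing the infinite ones, put
\[d^S(s,\chi)=\prod_{i=1}^mL^S(2s+2i-1,\chi^2).\]
This function is holomorphic and non-zero for $\mathrm{Re}\,s>0$.

\begin{proposition}\label{prop.singular}
Let $\mathrm{Re}\,s_0>0$. Then the Laurent coefficients of negative degree of $E(\cdot,f_s)$ at $s_0$ are singular.
\end{proposition}
\begin{proof}
We recall the argument from \cite{KR}. We may assume that $f_s$ is factorizable. If $\beta$ is non-degenerate, only the open Bruhat cell contributes to $E_\beta(g,f_s)$, which is therefore a product of local Jacquet integrals. For $S$ large, the product over the places outside $S$ is $d^S(s,\chi)^{-1}$. The remaining integrals are entire by \cite{Ka} and \cite{Wa88} (see also \cite[Section 5]{LR}). Hence $E_\beta(g,f_s)$ is holomorphic at $s_0$.
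\end{proof}

Let $\pi$ be an irreducible automorphic representation of $G(\A)$, and let $\varphi,\varphi'\in\pi$ and $f_s$ be factorizable. For a function $\xi$ on $H(F)\backslash H(\A)$, put
\[B(\xi,\varphi,\varphi')=\int_{(G(F)\backslash G(\A))^2}\xi(\iota(g_1,g_2))\varphi(g_1)\overline{\varphi'(g_2)}\,dg_1dg_2.\]
Since $V$ is anisotropic, every Lagrangian of $W$ is the graph of an element of $G(F)$. The doubling method (\cite[Part A]{GPSR}, \cite{LR}) gives
\begin{equation}\label{eq.doubling}
B(E(\cdot,f_s),\varphi,\varphi')=\frac{L^S(s+\frac12,\pi\times\chi)}{d^S(s,\chi)}\prod_{w\in S}Z_w(s),
\end{equation}
where all data are unramified outside $S$, $L^S(s,\pi\times\chi)$ is the partial standard $L$-function of degree $2m$, and
\[Z_w(s)=\int_{G(F_w)}f_{s,w}(\iota(g,1))\langle\pi_w(g)\varphi_w,\varphi'_w\rangle\,dg.\]

\begin{remark}\label{rem.sections}
The map $g\mapsto P\iota(g,1)$ is an open embedding of $G$ in $P\backslash H$. Hence every $\alpha\in C_c^\infty(G(F_w))$ defines an entire section, supported on the image, with $f_{s,w}(\iota(g,1))=\alpha(g)$. Given any $\varphi_w=\varphi'_w\ne0$, we can choose $\alpha$ so that $Z_w(s)$ is a non-zero constant. If $w$ is finite and $\varphi_w$ is fixed by an open compact subgroup $K_w$, we may take the characteristic function of $K_w$. The section is then right invariant under $\iota(K_w,1)$.
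\end{remark}

\section{Arthur parameters}
For a unitary cuspidal automorphic representation $\tau$ of $\GL_d(\A)$ and $b\ge1$, put
\[\tau[b]=\tau|\cdot|^{(b-1)/2}\boxplus\tau|\cdot|^{(b-3)/2}\boxplus\dots\boxplus\tau|\cdot|^{(1-b)/2}.\]
The following theorem is proved in \cite[Section 2.5]{Sh} from the weighted fundamental lemma, for which see \cite{HD}.

\begin{theorem}\label{th.transfer}
Let $\pi$ be an irreducible automorphic representation of $G(\A)$. Then there are unitary cuspidal representations $\tau_i$ of $\GL_{d_i}(\A)$ and integers $b_i\ge1$, with $\sum d_ib_i=2m$, such that $\boxplus_i\tau_i[b_i]$ is a weak transfer of $\pi$. That is, the infinitesimal characters at all infinite places, and the Satake parameters at almost all finite places, correspond under the standard representation of the $L$-group.
\end{theorem}

We also use the following theorem of Friedberg and Hoffstein \cite[Theorem A]{FH}.

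\begin{theorem}\label{th.FH}
Let $\tau$ be a unitary cuspidal representation of $\GL_2(\A)$ which is not self-dual, and $S_0$ a finite set of places. Then there is a quadratic Hecke character $\chi_1$, trivial at all places in $S_0$, such that $L(\frac12,\tau\otimes\chi_1)\ne0$.
\end{theorem}

Given $\pi$, we fix a finite set $S_0$ of places, containing $v$ and the infinite and dyadic places, outside which $V$ and $\pi$ are unramified and the Satake parameters in Theorem \ref{th.transfer} correspond. Given also $\chi$, we let $S$ be the union of $S_0$ and the set of places where $\chi$ ramifies. Then
\begin{equation}\label{eq.factor}
L^S(s,\pi\times\chi)=\prod_i\prod_{k=0}^{b_i-1}L^S\Bigl(s-\frac{b_i-1}2+k,\tau_i\otimes\chi\Bigr).
\end{equation}

\begin{proposition}\label{prop.dichotomy}
Suppose that at every real place $\pi$ has the infinitesimal character of an algebraic representation of $\SO(2m,\CC)$. Let $\sigma$ be an integer with $3\sigma\ge m$, and let $\delta\in\{0,1\}$. Then at least one of the following holds:
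\begin{itemize}
\item[(a)] there is $\chi$ with $\chi_{v_0}=\sgn^\delta$ and $\chi_v^{16}\neq1$ such that $L^S(s,\pi\times\chi)$ has no zero at $s=\sigma$;
\item[(b)] there is $\chi$ such that $L^S(s,\pi\times\chi)$ has a pole at an integer $l\ge\sigma+1$.
\end{itemize}
\end{proposition}
\begin{proof}
At each real place, the infinitesimal character of the transfer is a multiset of $2m$ integers in which only $0$ can be repeated. The entries of the infinitesimal character of $\tau_i$ thus lie in $(b_i-1)/2+\ZZ$. Their sum is zero, because the central character of $\tau_i$ is unitary. In particular, $b_i$ is odd whenever $d_i$ is odd. Call $\tau_i[b_i]$ \emph{long} if $b_i\ge2\sigma$. We note that
\begin{equation}\label{eq.ineq}
3(2\sigma+1)>2m,\qquad 4\cdot2\sigma>2m.
\end{equation}
By \cite{JS}, $L^S(s,\tau_i\otimes\chi)$ has no zero with $\mathrm{Re}\,s\ge1$.

First suppose that some long summand has $d_i=1$. Let $\eta[b]$ be such a summand with $b$ maximal. Then $b$ is odd, so $b\ge2\sigma+1$. We have $b_i\le b$ for every $i$, since otherwise $d_i\ge2$ and $2m>3b$, against \eqref{eq.ineq}. Take $\chi=\eta^{-1}$ and $l=(b+1)/2$. At $s=l$, all the arguments on the right of \eqref{eq.factor} are at least $1$, and one factor is the partial zeta function of $F$ at $1$. This gives (b).

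Next suppose that every long summand has $d_i\ge2$. By \eqref{eq.ineq} there is at most one, and it has $d_i\le3$. If $d_i=3$, then $b_i$ is odd, which \eqref{eq.ineq} also excludes. The summands which are not long contribute arguments at least $1$ at $s=\sigma$. Choose a Hecke character $\chi_0$ of finite order with $\chi_{0,v_0}=\sgn^\delta$, such that $\chi_0^{16}$ is highly ramified at all finite places in $S_0$. If there is no long summand, (a) holds with $\chi=\chi_0$.

It remains to treat one long summand $\tau[b]$ with $\tau$ on $\GL_2$. Let $(t_w,-t_w)$, with $t_w\ge0$, be the infinitesimal character of $\tau$ at a real place $w$. Then $t_w\ge(b-1)/2\ge\frac12$, since otherwise the entry $1$ would be repeated. As $\tau_w$ is unitary and generic, it is a discrete series, and its twists by characters of finite order have $L$-factor $\Gamma_\CC(s+t_w)$. If $\chi_0^{16}$ is ramified enough, the central character of $\tau\otimes\chi_0$ has order greater than two, and the $L$-factors of $\tau\otimes\chi_0$ at the finite places in $S_0$ are trivial. Apply Theorem \ref{th.FH} to $\tau\otimes\chi_0$, and put $\chi=\chi_0\chi_1$. The complete $L$-function of $\tau\otimes\chi$ is
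\[L^S(z,\tau\otimes\chi)\prod_{w\mid\infty}\Gamma_\CC(z+t_w).\]
It is non-zero at $z=\frac12$, for $z\ge1$, and for $z\le0$ by the functional equation. Each argument $z=\sigma-(b-1)/2+k$ in \eqref{eq.factor} lies in $\frac12\ZZ$ and satisfies $z+t_w\ge\sigma>0$. Hence $L^S(z,\tau\otimes\chi)\ne0$ at all of them, and (a) holds.
\end{proof}

\section{Main results}
We keep the notation of Section 2. Our main result is a statement on automorphic representations.

\begin{theorem}\label{th.main}
Let $\pi$ be an irreducible automorphic representation of $G(\A)$, and $K_v$ an open compact subgroup of $G(F_v)$. Suppose that
\begin{itemize}
\item[(C.1)] $j$ is an odd positive integer with $3j<2m-1$ and $2j<p$;
\item[(C.2)] the restriction of $\pi_{v_0}$ to $\SO^0(p,q)$ contains some $A_j(\lambda)$;
\item[(C.3)] $K_v$ is $\frac{j+1}2$-large.
\end{itemize}
Then $\pi_v$ has no non-zero $K_v$-fixed vector.
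\end{theorem}

We now give its geometric consequences. Let $K=K_v\times K^v$ be such that $\Gamma_K$ is torsion-free. Fix a $K$-stable lattice $\mathcal L$ in $V$ over the integers of $F$, and a prime ideal $\frkq$ of $F$ other than $v$. Let $\Gamma(\frkq^k)$ be the kernel of the action of $\Gamma_K$ on $\mathcal L/\frkq^k\mathcal L$, and $M(\frkq^k)$ the corresponding cover of $M_K$. These subgroups are normal and have trivial intersection, so the injectivity radius of $M(\frkq^k)$ tends to infinity. Moreover, $\Gamma(\frkq^k)=\Gamma_{K'}$ for some $K'$ with $K'_v=K_v$.

\begin{theorem}\label{th.hyperbolic}
Let $(p,q)=(n,1)$ with $n=2m-1$, and let $0<j<n/3$.
\begin{itemize}
\item[(1)] Suppose that $j$ is odd and $K_v$ is $\frac{j+1}2$-large. Then $H^j(M_K,E)=0$ for every finite dimensional representation $E$ of $\SO^0(n,1)$. In particular, $H^j(M(\frkq^k),E)=0$ for all $k$.
\item[(2)] Suppose that $j$ is even. Then $b_j(M(\frkq^k))>0$ for all large $k$.
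\end{itemize}
\end{theorem}

\begin{theorem}\label{th.Shimura}
Let $(p,q)=(2m-2,2)$, so that $M_K$ is a smooth projective variety of dimension $p$. Let $j<(p+1)/3$ be odd, and suppose that $K_v$ is $\frac{j+1}2$-large. Then the primitive part of $H^{j,j}(M_K)$ is zero. In particular, if $K_v$ is $1$-large, all the varieties $M(\frkq^k)$ have Picard number one.
\end{theorem}

\begin{remark}
An anisotropic skew-Hermitian space over $D_v$ has dimension at most three (\cite[Chapter 10, Section 3]{Sc}). So the Witt index of $V_v$ is at least $\lfloor m/2\rfloor-1$. For $m\ge4$ this is at least $(j+1)/2$ for every $j$ in (C.1). Thus for $m\ge4$ and any $V$, one subgroup $K_v$ satisfies (C.3) for all these $j$.
\end{remark}

\section{Ranks of local representations}
In this section all spaces and groups are taken over $F_v$. Let $\Pi$ be a smooth representation of $H=\U(W)$, and $X$ a totally isotropic subspace of $W$. For $u\in\Pi$, let $\supp_X(u)$ be the set of Hermitian forms $\beta$ on $X$ such that $u$ has non-zero image in the twisted Jacquet module $\Pi_{N_X,\psi_\beta}$.

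Through the Fourier transform on $N_X$, each open compact set $U$ of Hermitian forms on $X$ defines a projector $e_U$ on $\Pi$. We have $e_Uu=0$ if and only if $U$ does not meet $\supp_X(u)$. The set $\supp_X(u)$ is compact, and for $X'\subset X$ its image under restriction is $\supp_{X'}(u)$.

\begin{definition}
The \emph{rank} of $\Pi\neq0$ is the largest rank of a form $\beta$ on $\Delta$ with $\Pi_{N_\Delta,\psi_\beta}\ne0$.
\end{definition}

Any other Lagrangian gives the same number. Twisted Jacquet functors are exact, so the rank of an extension is the maximum of the ranks of its pieces.

\begin{lemma}\label{lem.any-X}
Let $X$ be a totally isotropic subspace of dimension $r<m$, and let $u\in\Pi$. If all the forms in $\supp_X(u)$ are degenerate, then $u$ generates a representation of rank less than $r$.
\end{lemma}
\begin{proof}
Let $\Delta'$ be a Lagrangian and $X'\subset\Delta'$ a subspace of dimension $r$. We claim that $\supp_{\Delta'}(u)$ contains a form of rank at least $r$ if and only if $\supp_{X'}(u)$ contains a non-degenerate form. The ``if'' part is clear. For the converse, note that $\supp_{\Delta'}(u)$ is stable under an open subgroup of $\GL(\Delta')$, because $u$ is smooth. If $\beta$ has rank at least $r$, the $g\in\GL(\Delta')$ for which $\beta$ is non-degenerate on $gX'$ form a non-empty Zariski open set, which meets every open subgroup. This proves the claim.

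Any two Lagrangians are joined by a chain in which consecutive members meet in dimension $m-1\ge r$. Starting from a Lagrangian containing $X$, we see that $\supp_{\Delta'}(u)$ consists of forms of rank less than $r$ for every $\Delta'$. The same then holds for all translates of $u$.
\end{proof}

We recall the Fourier--Jacobi functor (cf. \cite[Chapter 2]{MVW}, \cite{We}). Let $X$ be totally isotropic of dimension $r<m$, and $\beta$ a non-degenerate Hermitian form on $X$. Choose a totally isotropic $X^*$ dual to $X$, and put $W_0=(X\oplus X^*)^\perp$. Let $R$ be the unipotent radical of the stabilizer of $X$. Modulo the kernel of $\psi_\beta$, it is a Heisenberg group for the symplectic space $R/N_X=X\otimes W_0$, whose form is obtained from $\beta$ and $h$. Let $\widetilde H_0$ be the metaplectic double cover of $H_0=\U(W_0)$, and $\omega_\beta$ the Weil representation of $\widetilde H_0\ltimes R$. Unipotent subgroups of $H_0$ lift uniquely to $\widetilde H_0$, and we identify them with their lifts. By the Stone--von Neumann theorem,
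\[\Pi_{N_X,\psi_\beta}=\omega_\beta\otimes\mathcal J_\beta(\Pi),\]
where $\mathcal J_\beta$ is an exact functor to smooth representations of $\widetilde H_0$.

Let $\Delta_0$ be a Lagrangian of $W_0$, with stabilizer $P_0\subset H_0$. We have $N_{X\oplus\Delta_0}=N_X\times R_0\times N_{\Delta_0}$, where $R_0\cong X\otimes\Delta_0$ is a subgroup of $R$. The space of $\omega_\beta$ is the compact induction of $\psi_\beta\otimes1$ from $N_XR_0$ to $R$. An element over $b\in P_0$ acts on it by
\begin{equation}\label{eq.Weil}
\phi(y)\mapsto\gamma\,|\Nrd(b|_{\Delta_0})|^r\phi(b^{-1}yb),
\end{equation}
where $\gamma$ is an eighth root of unity, equal to $1$ on $N_{\Delta_0}$.

\begin{lemma}\label{lem.FJ}
If $\rk\Pi\le r$, then $N_{\Delta_0}$ acts trivially on $\mathcal J_\beta(\Pi)$ for every $\Delta_0$.
\end{lemma}
\begin{proof}
Otherwise there is a non-zero linear form on $\mathcal J_\beta(\Pi)$ which transforms under $N_{\Delta_0}$ by some $\psi_{\beta_0}$ with $\beta_0\ne0$. The linear form $\phi\mapsto\phi(1)$ on $\omega_\beta$ is invariant under $R_0$ and $N_{\Delta_0}$. The tensor product of the two transforms under $N_{X\oplus\Delta_0}$ by the character attached to $\beta\perp\beta_0$, which has rank greater than $r$.
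\end{proof}

\begin{proposition}\label{prop.quotient}
Let $s$ be real, and let $\Pi$ be a non-zero quotient of $I_v(s,\chi_v)$ of rank $r<m$. Then $s=m-\frac12-r$ and $\chi_v^{16}=1$.
\end{proposition}
\begin{proof}
Choose $X$ of dimension $r$ and a non-degenerate $\beta$ with $\mathcal J_\beta(\Pi)\ne0$. Put $I=I_v(s,\chi_v)$, and regard it as a space of sections of a line bundle on the variety of Lagrangians.

Suppose that a Lagrangian $\Delta'$ contains some $0\ne y\in X$. For $x\in X$, the element $t_{x+y,1}t_{x,-1}$ of $N_X$ stabilizes $\Delta'$ and acts on it unipotently. The character $\psi_\beta$ is not trivial on all these elements, since $\beta$ is non-degenerate. Hence only the open set of Lagrangians with $\Delta'\cap X=0$ contributes to $I_{N_X,\psi_\beta}$. The group $H_0\ltimes R$ acts transitively on this set, and the stabilizer of $X^*\oplus\Delta_0$ is $P_0R_0$. By induction in stages and \eqref{eq.Weil}, $\mathcal J_\beta(I)$ is the unnormalized induction to $\widetilde H_0$ of the character
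\[\gamma^{-1}\chi_v(\Nrd)\,|\Nrd|^{s+m-r-1/2}\]
of the preimage of $P_0$. Its contragredient is induced from $\gamma\chi_v^{-1}(\Nrd)|\Nrd|^{-s+m-r-1/2}$.

Let $H_0^+$ be the normal subgroup of $\widetilde H_0$ generated by all the $N_{\Delta_0}$. By Lemma \ref{lem.FJ}, the contragredient of $\mathcal J_\beta(I)$ contains a non-zero function which is right invariant under $H_0^+$, and hence also left invariant. Take $e\in\Delta_0$ and an isotropic $f\in W_0$ with $h(e,f)=1$. The transvections $t_{e,c}$ and $t_{f,c}$ generate a copy of $\SL_2(F_v)$. So for $z\in F_v^\times$ the group $H_0^+$ contains an element over the map $e\mapsto ez$, $f\mapsto fz^{-1}$, which has reduced norm $z^2$ on $\Delta_0$. It follows that $\chi_v(z)^{-2}|z|^{2(-s+m-r-1/2)}$ is an eighth root of unity for every $z$. This gives both assertions.
\end{proof}

The next lemma is where the parity of the rank and the ramification of $D$ enter.

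\begin{lemma}\label{lem.Weil}
Let $r=2a-1$, and let $L\subset W_0$ be a hyperbolic lattice of index $a$. Then no non-zero vector of $\omega_\beta$ is fixed by all the $t_{y,c}$ with $y\in L$ isotropic and $c\in\frko$.
\end{lemma}
\begin{proof}
First let $a=1$, and let $e,f$ be the basis of $L$. The transvections $t_{e,c}$ and $t_{f,c}$ act only on the tensor factor of $\omega_\beta$ belonging to the plane $eD_v\oplus fD_v$. This factor is the Weil representation of $\SL_2(F_v)$ on the Schwartz space $\mathcal S(D_v)$, for a quadratic form $\kappa\Nrd$ with $\kappa\in F_v^\times$. Thus $t_{e,c}$ is multiplication by $\psi_v(c\kappa\Nrd(z))$, and $t_{f,c}$ is its conjugate by the Fourier transform with kernel $\psi_v(\kappa\Trd(z\bar z'))$. Rescaling $\kappa$, we may assume that $\psi_v$ has conductor $\frko$. Let $k$ be the valuation of $\kappa$.

If $\phi$ is fixed, then $\phi$ and its Fourier transform are both supported in
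\[\{z\in D_v\mid\kappa\Nrd(z)\in\frko\}=\frkP^{-k}.\]
The different of $\frkO$ is $\frkP$, so the dual lattice of $\frkP^{-k}$ is $\frkP^{-k-1}$. Hence $\phi$ is supported in $\frkP^{-k}$ and invariant under translation by the strictly larger lattice $\frkP^{-k-1}$. This forces $\phi=0$.

For general $a$, we first show that any $a-1$ vectors of $W_0$ are orthogonal to some hyperbolic sublattice of $L$ of index one. By projection, we may assume that the vectors lie in the span of $L$. Let $y=\sum(e_ix_i+f_ix_i')\ne0$ be one of them. The group $\U(L)$ contains the map $e_i\mapsto f_i$, $f_i\mapsto-e_i$, the group $\GL_a(\frkO)$, and the maps $(x,x')\mapsto(x,x'+Tx)$ with $T$ Hermitian over $\frkO$. Using the first two, we arrange that $x_i=0$ for $i<a$ and that $x'_ix_a^{-1}\in\frkO$ for all $i$. Taking $T_{ia}=-x_i'x_a^{-1}$ for $i<a$, we move $y$ into the plane spanned by $e_a,f_a$. We now repeat this in the first $a-1$ planes, with the projections of the other vectors. In the end all the vectors are orthogonal to $e_1,f_1$, as required.

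Non-degenerate Hermitian forms over $D_v$ are classified by their dimension (\cite[Chapter 10, Section 1]{Sc}). So $\beta$ is the orthogonal sum of a form $\beta_1$ of dimension one and of $a-1$ hyperbolic planes. Accordingly, $\omega_\beta$ is realized on Schwartz functions $\phi:W_0^{a-1}\to\omega_{\beta_1}$, and a transvection $t$ acts by $(t\phi)(y)=\omega_{\beta_1}(t)\phi(t^{-1}y)$. Suppose that $\phi$ is fixed, and let $y\in W_0^{a-1}$. Choose a hyperbolic sublattice $e\frkO\oplus f\frkO$ of $L$ orthogonal to the components of $y$. Then $\phi(y)$ is fixed by $t_{e,c}$ and $t_{f,c}$ for all $c\in\frko$. By the case $a=1$, we get $\phi(y)=0$.
\end{proof}

\begin{theorem}\label{th.local}
Let $j$ be odd with $3j\le2m-1$, and let $L\subset W$ be a hyperbolic lattice of index $(j+1)/2$. Let $\Pi$ be a smooth representation of $H$ of rank at most $j$. Then every $\U(L)$-fixed vector $u\in\Pi$ generates a representation of rank less than $j$.
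\end{theorem}
\begin{proof}
The space $L^\perp$ has Witt index $m-(j+1)/2\ge j$. So we can choose $X$ and $X^*$ of dimension $j$ inside $L^\perp$, and then $L\subset W_0$. Let $\beta$ be a non-degenerate form on $X$. The image of $u$ in $\omega_\beta\otimes\mathcal J_\beta(\Pi)$ is fixed by the transvections of Lemma \ref{lem.Weil}, since they lie in $\U(L)$. By Lemma \ref{lem.FJ} they act trivially on the second factor. Hence the image is zero by Lemma \ref{lem.Weil}. The assertion now follows from Lemma \ref{lem.any-X}.
\end{proof}

\section{Preliminary results}
We return to the global setting. The \emph{$v$-rank} of a smooth function on $H(F)\backslash H(\A)$ is the rank of the representation of $H(F_v)$ which it generates.

\begin{proposition}\label{prop.poles}
Let $f_s$ be a factorizable holomorphic section of $I(s,\chi)$, and let $s_0>0$ be real. Let $\xi\ne0$ be a Laurent coefficient of negative degree of $E(\cdot,f_s)$ at $s_0$. Then $\chi_v^{16}=1$, and the $v$-rank of $\xi$ is at most $m-\frac12-s_0$.
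\end{proposition}
\begin{proof}
We first check that a singular function $\xi'$ has $v$-rank less than $m$ (cf. \cite{Ho}). Let $U$ be an open compact set of non-degenerate forms on $\Delta_v$. If $g\in H(\A)$ and $g_v\in P(F_v)$, then $(e_U\xi')_\beta(g)$ equals $\xi'_\beta(g)$ if the transform of $\beta$ by $g_v$ lies in $U$, and is zero otherwise. It vanishes in both cases, so $e_U\xi'(g)=0$. Since $H(F)P(F_v)$ is dense in $H(F_v)$, we get $e_U\xi'=0$. This applies to all translates of $\xi'$.

Let $\mathcal O$ be the ring of germs of holomorphic functions at $s_0$, and $\mathcal I$ the $\mathcal O$-module of germs of holomorphic sections of $I_v(s,\chi_v)$. Fix the components of $f_s$ away from $v$, and let the component at $v$ run through $\mathcal I$. Let $\mathcal P$ be the space of principal parts at $s_0$ of the resulting Eisenstein series. It is a quotient of $\mathcal I$ as an $\mathcal O[H(F_v)]$-module. Since $I_v(s_0,\chi_v)$ is admissible and finitely generated, Nakayama's lemma shows that $\mathcal I$ is finitely generated over $\mathcal O[H(F_v)]$. Hence a power of $s-s_0$ kills $\mathcal P$.

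The graded pieces of the finite filtration $(s-s_0)^i\mathcal P$ are quotients of $I_v(s_0,\chi_v)$. They have rank less than $m$, by Proposition \ref{prop.singular} and the first paragraph. Since $\mathcal P\ne0$, Proposition \ref{prop.quotient} gives $\chi_v^{16}=1$ and $\rk\mathcal P=m-\frac12-s_0$. Finally, $\xi$ lies in an $H(F_v)$-equivariant image of $\mathcal P$.
\end{proof}

\begin{lemma}\label{lem.arch}
Suppose that $\pi_{v_0}$ contains $A_j(\lambda)$ with $j\le m-2$, and put $\sigma=m-1-j$. Then there are $\delta\in\{0,1\}$, an entire section of $I_{v_0}(s,\sgn^\delta)$ and vectors $\varphi_{v_0},\varphi'_{v_0}$ such that $Z_{v_0}(s)$ continues meromorphically to a half-plane containing $\sigma-\frac12$ and has a pole there.
\end{lemma}
\begin{proof}
We work over $\RR$, with the quadratic space $V_\RR$. The map $Pg\mapsto g^{-1}\Delta$ identifies $P\backslash H$ with a component $\Omega$ of the variety of Lagrangians of $V_\RR\oplus V_\RR$. It sends $\iota(g,1)$ to the graph $\{(y,gy)\}$. Fix a basis of $\Delta$, and transport it by $g^{-1}$. An element of $I_{v_0}(s,\sgn^\delta)$ becomes a function of a Lagrangian with a basis. A change of basis of determinant $x^{-1}$ multiplies it by $\sgn(x)^\delta|x|^{s+m-1/2}$.

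Let $U^\pm\subset G$ be the unipotent radical of the stabilizer of $\RR e_\pm$. Let $V_1$ be the orthogonal complement of $e_\pm$, with basis $(y_i)$, and put $G_1=\SO(V_1)$. Consider
\[g=n_1a(x)g_1n_2\qquad(n_1\in U^-,\ g_1\in G_1,\ n_2\in U^+).\]
The graph of $g$ has the basis obtained by applying $\iota(n_2^{-1},n_1)$ to
\begin{equation}\label{eq.basis}
(xe_+,e_+),\qquad(e_-,xe_-),\qquad(y_i,g_1y_i).
\end{equation}
These vectors still span a Lagrangian when $x=0$. Its intersections with the two copies of $V_\RR$ then determine $n_2$ and $n_1$, and these determine $g_1$. So we get an injective morphism from $U^-\times\mathbb G_a\times G_1\times U^+$ to $\Omega$. Both varieties are smooth of the same dimension, so it is an open immersion.

Choose $\alpha_1\in C_c^\infty(U^-)$ and $\alpha_2\in C_c^\infty(G_1U^+)$ supported near the identity, and $\alpha_0\in C_c^\infty(\RR)$ equal to $1$ near $0$. Let $f_s^\delta$ be the section, supported in this open set, whose value on the above basis is $\alpha_1(n_1)\alpha_0(x)\alpha_2(g_1n_2)$. It is entire. Take $(e_+,e_+),(e_-,e_-),(y_i,y_i)$ as the basis of $\Delta$. Then the basis attached to $\iota(g,1)$ differs from the one given by \eqref{eq.basis} by a matrix of determinant $x^{-1}$. Hence
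\[f_s^\delta(\iota(g,1))=\sgn(x)^\delta|x|^{s+m-1/2}\alpha_1(n_1)\alpha_0(x)\alpha_2(g_1n_2).\]

The Haar measure is $|x|^{2-2m}dn_1\,d^\times x\,dg_1dn_2$. Take $\varphi_{v_0},\varphi'_{v_0}$ in $J=A_j(\lambda)$, and let $Z^\delta(s)$ be the zeta integral of $f_s^\delta$. The contributions of $x<0$ cancel in the sum over $\delta$, and we obtain
\[Z^0(s)+Z^1(s)=2\int_{-\infty}^\infty\alpha_0(e^{-t})e^{(m-3/2-s)t}\langle J(a(e^{-t}))u,u'\rangle\,dt,\]
where $u=J(\alpha_2)\varphi_{v_0}$ and $u'=J(\alpha_1)^*\varphi'_{v_0}$. By Proposition \ref{prop.VZ} (3), we can choose the vectors, and then approximate identities $\alpha_1,\alpha_2$, so that $p_{-j}(t;u,u')\ne0$. The right-hand side then continues meromorphically to $\mathrm{Re}\,s>m-\frac32-j-\epsilon$, with a pole at $m-\frac32-j=\sigma-\frac12$. The contribution of $x<0$ continues to the same half-plane, by the same expansion with $u$ replaced by the projection of $\pi_{v_0}(a(-1))u$ to $J$. So both $Z^\delta(s)$ continue, and one of them has the required pole.
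\end{proof}

\begin{lemma}\label{lem.Pfaffian}
Suppose that $\pi_{v_0}$ contains $A_j(\lambda)$ with $j\le m-2$. Let $\varphi\in\pi$ be factorizable, with $\varphi_{v_0}$ a highest weight vector of the representation of $\SO(p)$ in Proposition \ref{prop.VZ} {\rm (2)}. If $\xi$ has $v$-rank less than $j$, then $B(\xi,\varphi,\varphi')=0$ for every $\varphi'$.
\end{lemma}
\begin{proof}
For a global form $\beta$ and $g\in H(\A)$ with $g_v=1$, the linear form $\xi'\mapsto\xi'_\beta(g)$ transforms by $\psi_\beta$ under $N_\Delta(F_v)$. Applying it to the $H(F_v)$-translates of $\xi$, we see that $\xi_\beta=0$ whenever $\rk\beta\ge j$.

Put $W_\CC=(V_\RR\oplus V_\RR)\otimes\CC$, and let $\mathfrak h=\wedge^2W_\CC$ be the complexified Lie algebra of $H(F_{v_0})$. The Pfaffian, followed by symmetrization, gives an equivariant map to the enveloping algebra,
\[\Pf:\wedge^{2j}W_\CC\to\mathrm{Sym}^j\mathfrak h\to\mathcal U(\mathfrak h),\qquad w_1\wedge\dots\wedge w_{2j}\mapsto\Pf\bigl((w_i\wedge w_k)_{i,k}\bigr).\]
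Let $Y$ be the space of $w\in\wedge^{2j}W_\CC$ such that $\Pf(w)$, acting by differentiation on the left, kills $\xi$. The Lie algebra of $N_\Delta$ is $\wedge^2\Delta_\CC$, and a Hermitian form of rank $r$ on $\Delta$ becomes an alternating form of rank $2r$ on the $2m$-dimensional space $\Delta_\CC$. For $w_i\in\Delta_\CC$, the operator $\Pf(w_1\wedge\dots\wedge w_{2j})$ multiplies $\xi_\beta$ by a constant times the Pfaffian of $(\beta(w_i,w_k))$. This is zero if $\rk\beta<j$. Hence $Y\supset\wedge^{2j}\Delta_\CC\neq0$.

The space $Y$ is stable under $H(F)$, since $\xi$ is left invariant. Now $H(F)$ is Zariski dense in $H$, and $\wedge^{2j}W_\CC$ is irreducible because $2j<2m$. So $Y=\wedge^{2j}W_\CC$. As the image of $\Pf$ is stable under conjugation, it also kills $\xi$ when it acts on the right.

Let $V_2\subset V_\RR\oplus0$ be the positive definite subspace of dimension $2j$ on which the first $j$ factors of the maximal torus of $\SO(p)$ act. A generator of $\wedge^{2j}V_2$ is sent by $\Pf$ to a non-zero central element $z$ of $\mathcal U(\mathfrak{so}(V_2))$ of degree $j$. A reflection of $V_2$ sends $z$ to $-z$, so its Harish-Chandra image is a non-zero multiple of the product of the coordinates. The vector $\varphi_{v_0}$ is a highest weight vector for $\mathfrak{so}(V_2)$. Therefore $z$ acts on $\varphi$ by a non-zero multiple of
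\[\prod_{i=1}^j(\lambda_i+q+j-i)\ne0.\]
Integration by parts gives $B(\xi,z\varphi,\varphi')=(-1)^jB(z\xi,\varphi,\varphi')=0$, and the assertion follows.
\end{proof}

\section{Proof of Theorem \ref{th.main}}
Put $\sigma=m-1-j$. Both $3j$ and $2m-1$ are odd, so (C.1) gives $3j\le2m-3$. Hence $3\sigma\ge m$, and in particular $\sigma\ge1$. At the real places other than $v_0$, the representation $\pi$ is finite dimensional. By Proposition \ref{prop.VZ} (1), we may therefore apply Proposition \ref{prop.dichotomy}. We do so with the number $\delta$ of Lemma \ref{lem.arch}.

Suppose that (a) holds. In \eqref{eq.doubling}, use the data of Lemma \ref{lem.arch} at $v_0$, and those of Remark \ref{rem.sections} at the other places in $S$. The right-hand side then has a pole at $s=\sigma-\frac12>0$. Since $\chi_v^{16}\ne1$, the left-hand side is holomorphic there by Proposition \ref{prop.poles}. This is a contradiction.

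Hence (b) holds, and $L^S(s,\pi\times\chi)$ has a pole at an integer $l\ge\sigma+1$ for some $\chi$. Suppose that $\pi_v^{K_v}\neq0$. Choose a non-zero factorizable $\varphi$, unramified outside $S$, with $\varphi_v$ fixed by $K_v$ and $\varphi_{v_0}$ as in Lemma \ref{lem.Pfaffian}. At every place in $S$ use a section as in Remark \ref{rem.sections}, taking the characteristic function of $K_v$ at $v$. By \eqref{eq.doubling}, $B(E(\cdot,f_s),\varphi,\varphi)$ has a pole at $s_0=l-\frac12$. So there is a Laurent coefficient $\xi$ of negative degree of $E(\cdot,f_s)$ at $s_0$ such that
\begin{equation}\label{eq.nonzero}
B(\xi,\varphi,\varphi)\ne0.
\end{equation}
By Proposition \ref{prop.poles}, the $v$-rank of $\xi$ is at most
\[m-\tfrac12-s_0=m-l\le m-1-\sigma=j.\]
The function $\xi$ is right invariant under $\iota(K_v,1)$. By (C.3), this group contains $\U(L)$ for a hyperbolic lattice $L\subset V_v\oplus0\subset W_v$ of index $(j+1)/2$. Theorem \ref{th.local} shows that the $v$-rank of $\xi$ is less than $j$. Then Lemma \ref{lem.Pfaffian} contradicts \eqref{eq.nonzero}. Hence $\pi_v^{K_v}=0$. \qed

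\section{Proofs of Theorems \ref{th.hyperbolic} and \ref{th.Shimura}}
In Theorem \ref{th.hyperbolic} (1) and in Theorem \ref{th.Shimura}, the integer $j$ is odd and $3j<2m-1$. As in Section 8, this gives $j\le m-2$, so $2j<p$ and (C.1) holds. The vanishing statements therefore follow from Proposition \ref{prop.Matsushima} and Theorem \ref{th.main}. For $q=2$ and $j=1$ we get $\dim H^{1,1}(M_K)=1$, so the Picard number is one.

It remains to prove Theorem \ref{th.hyperbolic} (2). We follow the method of Bergeron and Clozel \cite{BC13}, keeping track of the level. They prove that for $j\le n/2-1$ there is $\epsilon>0$ such that every non-zero eigenvalue of the Laplacian on $j$-forms, on every congruence quotient of $\HH^n$ attached to $G$, is at least $\epsilon$. Here $j\ge2$ and $n>3j$, so $j\le n/2-1$.

Choose a subspace $V'\subset V$ of dimension $j/2$ which is positive definite at $v_0$. Let $\Lambda$ be the subgroup of $\Gamma_K$ which fixes $V'$ pointwise. It acts cocompactly on a totally geodesic $\HH^{n-j}\subset\HH^n$, and preserves its orientation. So $\Lambda\backslash\HH^n$ is conformally compact, and
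\[H^j_c(\Lambda\backslash\HH^n,\RR)\cong H_{n-j}(\Lambda\backslash\HH^{n-j},\RR)\cong\RR.\]
For $j<(n-1)/2$, this group is isomorphic to the space of $L^2$ harmonic $j$-forms (\cite{Ma}). Cutting off a non-zero harmonic form, we get a compactly supported $j$-form $\omega$ on $\Lambda\backslash\HH^n$ with $\|d\omega\|^2+\|d^*\omega\|^2<\epsilon\|\omega\|^2$.

The congruence subgroups $\Gamma_k=\Lambda\,\Gamma(\frkq^k)$ decrease with $k$. Their intersection is $\Lambda$, because an element of $\Gamma_k$ fixes $V'\cap\mathcal L$ modulo $\frkq^k\mathcal L$. Hence the support of $\omega$ embeds in $\Gamma_k\backslash\HH^n$ for large $k$. The Laplacian on $j$-forms of this manifold then has an eigenvalue less than $\epsilon$, which must be zero. Thus $b_j(M(\frkq^k))\ge b_j(\Gamma_k\backslash\HH^n)>0$. \qed

\section{Examples}
Let $F=\QQ(\sqrt2)$, and let $v_0$ be the real place at which $\sqrt2>0$. Let $D$ be generated by $\mathbf i,\mathbf j$ with
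\[\mathbf i^2=-1,\qquad\mathbf j^2=7,\qquad\mathbf{ij}=-\mathbf{ji}.\]
It splits at both real places. The prime $7$ splits in $F$, and $-1$ is not a square modulo $7$. So $D$ ramifies at both places above $7$, and we let $v$ be one of them.

A pure quaternion $x\neq0$ defines a skew-Hermitian line $\langle x\rangle$. At a real place, the corresponding binary quadratic form is definite if $x^2<0$ and indefinite if $x^2>0$. We normalize signs so that $\langle\mathbf i\rangle$ is positive definite. Put
\[V=\langle\mathbf i\rangle^{\perp(m-1)}\perp\langle x\rangle.\]
Skew-Hermitian spaces over $D_v$ are classified by dimension and discriminant (\cite[Chapter 10, Section 3]{Sc}), so $\langle\mathbf i\rangle\perp\langle\mathbf i\rangle$ is hyperbolic at $v$. Hence there is a $\lfloor(m-1)/2\rfloor$-large subgroup $K_v$. It satisfies (C.3) for every odd $j\le m-2$. We choose $K^v$ so small that $\Gamma_K$ is torsion-free, and take $\frkq=(3)$.

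\smallskip
(1) Let $x=\mathbf i+(3+2\sqrt2)\mathbf j$. Then $x^2=-1+7(3+2\sqrt2)^2$ is positive at $v_0$. At the other real place, all the elements of the segment from $\mathbf i$ to $x$ have negative square, so $\langle x\rangle$ is positive definite there. Thus $(p,q)=(2m-1,1)$, and Theorem \ref{th.hyperbolic} applies. For $m=6$ and $k$ large, Poincar\'e duality shows that the $11$-manifold $M(\frkq^k)$ has
\[b_1=b_3=b_8=b_{10}=0,\qquad b_2=b_9>0.\]
For $m=9$ and $k$ large, the $17$-manifold $M(\frkq^k)$ has $b_1=b_3=b_5=0$ and $b_2,b_4>0$.

\smallskip
(2) Let $x=(1-\sqrt2)\mathbf i$. Then $\langle x\rangle$ is negative definite at $v_0$ and positive definite at the other real place. Thus $(p,q)=(2m-2,2)$, and Theorem \ref{th.Shimura} applies.

\smallskip
These examples give the following theorem.

\begin{theorem}\label{th.examples}
For every odd $n\ge5$, the manifolds $M(\frkq^k)$ of {\rm (1)}, with $m=(n+1)/2$ and $k$ large, form a tower as in Theorem \ref{th.intro}. In every even dimension $p\ge4$, the varieties $M(\frkq^k)$ of {\rm (2)} form a tower of compact connected Shimura varieties of Picard number one whose injectivity radius tends to infinity.
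\end{theorem}

\end{document}
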